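# A one-loop auction for submodular Nash social welfare

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Vondrák showed that the optimal Nash social welfare can be estimated within a factor $e^3/(e-1)^2\approx 6.80$ for coverage functions, sums of matroid rank functions, and certain matching valuations. We give a one-page elementary proof of a stronger statement: for all monotone submodular valuations, a deterministic ascending auction finds a $(2+\varepsilon)$-approximate allocation in polynomial time. The analysis uses only diminishing marginal values and the AM–GM inequality. The best previous ratio was $3.56+\varepsilon$. The auction's prices also show that the Li–Vondrák relaxations for these classes have integrality gap at most $3$.

## 1. Introduction

There are $n$ agents and a set $M$ of $m$ items. Agent $i$ has a monotone valuation $v_i:2^M\to\mathbb Q_{\ge0}$ with $v_i(\emptyset)=0$. Write $v_i(j\mid B)=v_i(B\cup\{j\})-v_i(B)$. The valuation is *submodular* if $v_i(j\mid B)$ is nonincreasing in $B$. An allocation $S=(S_1,\dots,S_n)$ consists of disjoint sets of items, and its *Nash social welfare* is
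$$\mathrm{NSW}(S)=\Big(\prod_i v_i(S_i)\Big)^{1/n}.$$
Let $\mathrm{OPT}$ be the maximum over all allocations. For a vector $p$, write $p(T)=\sum_{j\in T}p_j$.

### Previous results

The main theorem of Li and Vondrák [1] is that $\mathrm{OPT}$ can be estimated in polynomial time within the factor $\frac1e(1-\frac1e)^2\approx 1/6.80$ for several submodular classes. These are weighted matroid rank functions, bipartite matching valuations with a matroid constraint, and sums of such functions, including coverage functions. Their proof bounds the integrality gap of a relaxation extending that of Anari et al. [2]. It uses real stable polynomials, contention resolution schemes and the FKG inequality. It does not find an allocation in polynomial time.

Later algorithms find allocations for all monotone submodular valuations:

| Source | Ratio | Method |
|---|---|---|
| Li, Vondrák [3] | $380$ | matching, continuous relaxation, rounding, rematching |
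| Chekuri, Kulkarni, Mehta, Vondrák [4] | $5$ | matching, continuous relaxation, cycle cancelling, rematching |
| Garg, Husić, Li, Végh, Vondrák [5] | $4+\varepsilon$ | matching, local search, rematching |
| Bei, Feng, Hu, Li, Zhang [6] | $3.56+\varepsilon$ | configuration LP, dependent rounding, computer-assisted analysis |

The last result, which also allows weighted agents, is the best ratio we know of; see the recent account in [7].

The simplest previous proof we know of the estimation theorem is that of [5]. Its algorithm has three phases, the second of which runs on modified valuations. Its analysis combines a price argument at a local optimum with an alternating-path "rematching lemma".

### What is new

Throughout, $\varepsilon\in(0,1]$ is rational.

**Theorem 1.** *For monotone submodular valuations given by value oracles, a deterministic algorithm finds an allocation $S$ with*
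$$\mathrm{OPT}\le 2(1+\varepsilon)\,\mathrm{NSW}(S).$$
*It makes $O\big(\frac m\varepsilon(nL+\log m)\big)$ iterations of $O(nm)$ oracle calls each, where $L$ bounds the bit length of the values, and runs in polynomial time.*

Already for $\varepsilon=1$, the number $\mathrm{NSW}(S)$ lies in $[\mathrm{OPT}/4,\mathrm{OPT}]$, which proves the theorem of [1]. The algorithm is one loop on the original valuations, and the analysis is two short lemmas. There is no relaxation, rounding, initial weighted matching or rematching. The same inequality gives both the ratio and the running time. As in [1], but unlike in [5], the number of steps depends on the bit length of the values.

**Section 2 is the entire proof of Theorem 1.** The rest of the paper shows that the same method also improves the integrality gap bounds of [1]:

- Section 3 lowers the bound for the submodular classes from $6.80$ to $3$.
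- The appendix lowers the bound for the non-submodular $k$-dimensional matching valuations from $e^2k$ to $4k$.

In [1] these bounds are phrased as guarantees on the expected product of values under particular random roundings. We replace those roundings rather than reanalyse them: our allocation satisfies the stronger inequality deterministically.

### Credit for ideas

Ascending auctions with small increments are classical [8], including versions with budgets [9]. Garg, Husić and Végh [10] use one to compute a fractional equilibrium that they then round for Nash welfare. Controlling spending up to one item is an idea of Barman, Krishnamurthy and Vaish [11]. Accounting for expensive items multiplicatively is due to Cole and Gkatzelis [12]. Bounds on relative value of the form $1+p(T)$ appear in [5].

The new ingredients are the buying rule below and the monotone quantity $\lambda_i$. Together they give a guarantee that survives when an agent loses items and her marginal values rise.

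## 2. The auction and the proof of Theorem 1

We have $\mathrm{OPT}>0$ exactly when the agents can be given distinct items of positive value. This is a bipartite matching test. If it fails, every allocation is optimal, so assume $\mathrm{OPT}>0$.

Each item $j$ has a *price* $p_j$, the amount last paid for it, and a slightly higher *asking price* $a_j$. Define $a_j$ and the best marginal value per unit of money by
$$a_j=(1+\varepsilon)p_j+\frac{\varepsilon}{m},\qquad\qquad \rho_i(B)=\max_{j\in M}\frac{v_i(j\mid B)}{a_j}.$$

> **Auction.** Start with all $S_i=\emptyset$ and all $p_j=0$.
>
> While some agent $i$ has $p(S_i)<1$ and $\rho_i(S_i)>v_i(S_i)$: choose an item $j$ attaining $\rho_i(S_i)$, take it from its owner (if any), add it to $S_i$, and set $p_j\leftarrow a_j$.

Items never sold may be handed out arbitrarily afterwards.

Prices only rise, and a price changes only when its item is bought. Unowned items have price $0$. Since an agent buys only while $p(S_i)<1$,
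$$p(S_i\setminus\{j\})<1\quad\text{if $j$ is the most recently bought item of }S_i. \tag{1}$$

For the analysis only, define at each moment
$$\lambda_i=\min_{B\subseteq M}\max\{v_i(B),\rho_i(B)\},\qquad\qquad u_i=\lambda_i\max\{1,p(S_i)\}.$$
As asking prices only rise, **$\lambda_i$ never increases**. Taking $B=S_i$ gives
$$\lambda_i\le\max\{v_i(S_i),\rho_i(S_i)\}. \tag{2}$$
In particular, whenever $i$ is about to buy $j$, we have $\lambda_i\le\rho_i(S_i)$, that is,
$$\lambda_i a_j\le v_i(j\mid S_i). \tag{3}$$

**Lemma 1.** *At all times, $v_i(S_i)\ge\lambda_i\,p(S_i)$.*

*Proof.* List $S_i$ as $j_1,\dots,j_r$ in order of latest purchase. When $i$ last bought $j_s$, she held a superset of $\{j_1,\dots,j_{s-1}\}$, she paid the current price $p_{j_s}$, and $\lambda_i$ was at least its current value. By (3) and submodularity,
$$v_i(j_s\mid\{j_1,\dots,j_{s-1}\})\ge\lambda_i p_{j_s}.$$
Sum over $s$. ∎

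**Lemma 2.** *At all times, $\mathrm{OPT}^n\le(2+2\varepsilon)^n\prod_i u_i$.*

*Proof.* Charge each agent's overspending to her latest item. That is, if $p(S_i)>1$, put $d_j=p(S_i)-1$ for the most recently bought $j\in S_i$. Put $d_j=0$ for all other items, and let $q=p-d$. Then $q\ge0$ by (1), and $q(S_i)\le1$ for every $i$. Thus
$$q(M)\le n,\qquad\qquad D:=\prod_j(1+d_j)=\prod_i\max\{1,p(S_i)\}. \tag{4}$$

Let $(O_1,\dots,O_n)$ be an optimal allocation, and let $B_i$ attain the minimum defining $\lambda_i$. By monotonicity and submodularity,
$$
\begin{aligned}
v_i(O_i)&\le v_i(B_i)+\sum_{j\in O_i}v_i(j\mid B_i)\\
&\le\lambda_i\big(1+a(O_i)\big)\\
&\le(1+\varepsilon)\lambda_i\big(1+p(O_i)\big)\\
&\le(1+\varepsilon)\lambda_i\big(1+q(O_i)\big)\prod_{j\in O_i}(1+d_j).
\end{aligned}
$$
Multiply over $i$. The sets $O_i$ are disjoint, so (4) and AM–GM give $\prod_i(1+q(O_i))\le2^n$. The factors $1+d_j$ contribute at most $D$, and $D\prod_i\lambda_i=\prod_i u_i$. ∎

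**The ratio.** When the auction stops, $u_i\le v_i(S_i)$ for every $i$:

- If $p(S_i)\ge1$, this is Lemma 1.
- If $p(S_i)<1$, then $\rho_i(S_i)\le v_i(S_i)$ by the stopping rule, and it follows from (2).

Lemma 2 now gives $\mathrm{OPT}\le2(1+\varepsilon)\,\mathrm{NSW}(S)$.

**The running time.** Taking $B=M$ shows $\lambda_h\le v_h(M)$ for every agent $h$. With Lemma 1, this gives $u_h\le v_h(M)$ at all times. An agent $i$ about to buy $j$ has $u_i=\lambda_i\le v_i(M)/a_j$, by (3). Substituting these bounds in Lemma 2 shows that every price paid satisfies
$$a_j\le K:=\frac{4^n\prod_h v_h(M)}{\mathrm{OPT}^n}\le 2^{O(nL)}.$$
After $s$ sales, an item has price $((1+\varepsilon)^s-1)/m$. So each item is sold at most $\log_{1+\varepsilon}(1+mK)=O((nL+\log m)/\varepsilon)$ times, and all prices have polynomial bit length. This proves Theorem 1. ∎

## 3. The integrality gap

We first put the valuations and relaxations of [1] in a common notation.

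**Valuations.** A *$k$-matching valuation*, for $k\ge2$, is given by a set of edges and $k-1$ matroids on that set. Each edge $e$ has an item $j(e)$ and a weight $w_e\ge0$. An edge set is *feasible* if its items are distinct and it is independent in every matroid. The value of $T\subseteq M$ is the largest weight of a feasible set whose items lie in $T$. Each $v_i$ is an explicitly given sum of such valuations.

The case $k=2$ contains all the submodular classes of [1]:

- One edge per item gives weighted matroid rank functions. Coverage functions are sums of these.
- For bipartite matchings, call an edge set independent if its right endpoints are distinct and independent in the given matroid.

As recalled in [1], these valuations are submodular. They can be evaluated by weighted matroid intersection.

**Relaxation.** We use two classical results of Edmonds [13]. The independence polytope of a matroid is $\{z\ge0: z(A)\le\operatorname{rank}(A)\text{ for all }A\}$. The intersection of two such polytopes is the convex hull of the common independent sets.

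A *fractional solution* has numbers $x_{ij}\ge0$ with $\sum_i x_{ij}\le1$. For each summand of $v_i$, it also has a vector $z$ that lies in the polytope of each of that summand's matroids and satisfies $\sum_{e:j(e)=j}z_e\le x_{ij}$ for all $j$. Let $c_{ij}$ be the sum of $w_ez_e$ over all edges at item $j$ in all summands of $v_i$. The relaxation of [1] is
$$\mathrm{REL}^n=\sup_{x,z}\ \inf_{y\in Y}\ \prod_i\sum_j c_{ij}y_j,\qquad Y=\Big\{y>0:\ \prod_{j\in J}y_j\ge1\text{ whenever }|J|=n\Big\}.$$

For an integral solution, the $n$ factors involve disjoint sets of variables, so every monomial of the product is at least $1$ on $Y$. Hence $\mathrm{REL}\ge\mathrm{OPT}$.

If $\mathrm{OPT}=0$, then $\mathrm{REL}=0$ as well. Indeed, by Hall's theorem, some set $A$ of agents has positive value only for items in a set $N$ with $|N|<|A|$. For $0<\eta<1$, the vector $y_j=\eta^{\mathbf 1[j\in N]-|N|/n}$ lies in $Y$. It makes the product $O(\eta^{|A|-|N|})$, which tends to $0$ with $\eta$. So we again assume $\mathrm{OPT}>0$.

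**Theorem 2.** *For $k=2$, the auction's allocation satisfies $\mathrm{REL}\le3(1+\varepsilon)\,\mathrm{NSW}(S)$. Hence $\mathrm{OPT}\le\mathrm{REL}\le3\,\mathrm{OPT}$.*

*Proof.* Fix a fractional solution. For all $t\in[0,1]^M$ and $B\subseteq M$,
$$\sum_j c_{ij}t_j\le v_i(B)+\sum_j x_{ij}t_j\,v_i(j\mid B). \tag{5}$$
To see this, consider one summand $v$. The vector $(t_{j(e)}z_e)_e$ lies in the polytope of its matroid and in that of the partition matroid "distinct items". So it is the vector of marginals of a random feasible set $F$. Every feasible $F$ satisfies
$$w(F)\le v(j(F))\le v(B)+\sum_{e\in F}v(j(e)\mid B).$$
Take expectations and add over the summands to get (5).

Now take $d,q,D,B_i$ from the proof of Lemma 2, and set
$$t_j=\frac1{1+d_j},\qquad y_j=D^{1/n}t_j.$$
Then $y\in Y$ by the definition of $D$. Applying (5) with $B=B_i$ gives
$$\sum_j c_{ij}t_j\le\lambda_i\Big(1+\sum_j x_{ij}t_ja_j\Big)\le(1+\varepsilon)\lambda_i\Big(1+\sum_j x_{ij}t_jp_j\Big). \tag{6}$$
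Moreover,
$$\sum_{i,j}x_{ij}t_jp_j\le\sum_j\frac{q_j+d_j}{1+d_j}\le q(M)+|\{j:d_j>0\}|\le2n. \tag{7}$$
By (6), (7) and AM–GM,
$$\prod_i\sum_j c_{ij}y_j\le(3+3\varepsilon)^nD\prod_i\lambda_i=(3+3\varepsilon)^n\prod_i u_i.$$
At termination $u_i\le v_i(S_i)$, which proves the first claim. Let $\varepsilon\to0$ for the second. ∎

## Appendix. Higher-dimensional matchings

For $k\ge3$ the valuations need not be submodular, and the appendix of [1] gives the factor $e^2k$. We run the same auction with a substitute for marginal values. An edge is accepted when it weighs more than twice what it would displace, a rule familiar from streaming matching [14] and online matroid intersection [15].

**Theorem 3.** *For sums of $k$-matching valuations, with matroids given by independence oracles, one can find in polynomial time an allocation $S$ and numbers $W_i\le v_i(S_i)$ such that*
$$\mathrm{REL}\le4k(1+\varepsilon)\Big(\prod_iW_i\Big)^{1/n}.$$

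*Proof.* Fix agent $i$. Let $E_i$ be the disjoint union of the edge sets of her summands, and for each $\ell\le k-1$ take the direct sum of their $\ell$-th matroids. Discard every edge that is a loop in some matroid. For $F\subseteq E_i$, define
$$F_{>s}=\{f\in F:w_f>s\},\qquad\theta(e,F)=\sum_{\ell=1}^{k-1}\int_0^\infty\mathbf 1\big[e\in\operatorname{span}_\ell(F_{>s})\big]\,ds.$$
This is computable in polynomial time and nondecreasing in $F$. It depends only on the part of $F$ in the summand of $e$.

Call $e$ *addable to $F$* if $w_e>2\theta(e,F)$. For an item $j$, choose from each summand a heaviest addable edge at $j$, if there is one. Let $g_i(j\mid F)$ be the total weight of the chosen edges. We need two facts.

**(a)** *For every fractional solution, every $t\in[0,1]^M$ and every $F\subseteq E_i$,*
$$\sum_jc_{ij}t_j\le2(k-1)\,w(F)+\sum_jx_{ij}t_j\,g_i(j\mid F).$$

Addable edges contribute at most the last sum. Since $z(\operatorname{span}_\ell(F_{>s}))\le|F_{>s}|$, the other edges contribute at most
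$$2\sum_ez_e\,\theta(e,F)\le2(k-1)\int_0^\infty|F_{>s}|\,ds=2(k-1)\,w(F).$$

**(b)** *If $F$ can be ordered so that each edge is addable to the set of its predecessors, then $F$ has a subset of weight at least $w(F)/2$ that is independent in all the matroids.*

By the greedy algorithm, a heaviest subset $I_\ell\subseteq F$ independent in matroid $\ell$ has weight $\int_0^\infty\operatorname{rank}_\ell(F_{>s})\,ds$. Build $F$ in the given order. Adding $e$ to its predecessors $P$ raises this integral by at least $w_e$ minus the $\ell$-th term of $\theta(e,P)$. Hence $\sum_\ell w(F\setminus I_\ell)\le w(F)/2$, and $\bigcap_\ell I_\ell$ is the required subset.

*The auction.* Each agent also keeps an edge set $F_i$, initially empty. Run the auction with $w(F_i)$ in place of $v_i(S_i)$ and $g_i(j\mid F_i)$ in place of $v_i(j\mid S_i)$. When $i$ buys $j$, its previous owner (possibly $i$ herself) deletes her edges at $j$. Then $i$ inserts the edges that defined $g_i(j\mid F_i)$.

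The set $F_i$ uses only items of $S_i$ and has at most one edge per item in each summand. In order of insertion it satisfies the hypothesis of (b), because deletions only lower $\theta$. Therefore $W_i:=w(F_i)/2\le v_i(S_i)$.

*Analysis.* Put
$$\lambda_i=\min_{F\subseteq E_i}\max\Big\{w(F),\ \max_j\frac{g_i(j\mid F)}{a_j}\Big\},\qquad u_i=\lambda_i\max\{1,p(S_i)\}.$$
Again $\lambda_i$ never increases, and (1)–(4) hold with the same substitutions. By (3), the edges of $F_i$ at each item $j\in S_i$ weigh at least $\lambda_ip_j$. So $w(F_i)\ge\lambda_ip(S_i)$ at all times. At termination, the two cases of Section 2 give $u_i\le w(F_i)=2W_i$.

By (a), inequality (6) holds with $2(k-1)$ in place of the leading $1$ inside both large parentheses. With (7) and AM–GM, this gives at all times
$$\mathrm{OPT}^n\le\mathrm{REL}^n\le\big(2k(1+\varepsilon)\big)^n\prod_iu_i. \tag{8}$$
At termination this is the claimed bound.

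Finally, no edge is addable to $E_h$, so $\lambda_h\le w(E_h)$, and hence $u_h\le w(E_h)$ for every agent $h$. A buyer $i$ has $u_i\le w(E_i)/a_j$. By (8), no price exceeds $(4k)^n\prod_hw(E_h)/\mathrm{OPT}^n$. As in Section 2, the number of sales is therefore polynomial. ∎
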